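\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\LOCAL}{\textsf{LOCAL}}

\begin{document}

\title{A Measurable Johansson-Type Theorem for Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the measurable Brooks bound for directed graphs becomes sublinear once digons are forbidden. More generally, if a Borel digraph has in- and out-degrees at most $d$ and contains no complete symmetric digraph on $r$ vertices, then it has measurable and Baire-measurable dicolorings with $O(d(r/\log d)^{c})$ colors, where $c>0$ is an absolute constant. For fixed $d$, such dicolorings of $n$-vertex digraphs are found by a randomized \LOCAL{} algorithm in $(\log\log n)^{O(1)}$ rounds. The same framework shows that $K_r$-free Borel graphs of maximum degree $d$ have measurable proper colorings with $O(rd\log\log d/\log d)$ colors.
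\end{abstract}

\maketitle

\section{Introduction}

Brooks's theorem \cite{brooks} saves one color over the greedy bound for graphs of maximum degree $d\geq3$ that do not contain $K_{d+1}$. Forbidding a clique of fixed size saves almost all of the colors.

\begin{thm}\cite{joh1}, \cite{joh2}\label{thm:joh}
Let $G$ be a finite graph of maximum degree $d$. If $G$ is triangle-free, then $\chi(G)=O(d/\log d)$. If $G$ is $K_r$-free, then $\chi(G)=O(rd\log\log d/\log d)$.
\end{thm}

For fixed $r$, the factor $\log\log d$ was recently removed in \cite{oai}. None of these results holds for Borel colorings, since Marks \cite{marks} constructed acyclic $d$-regular Borel graphs that need $d+1$ Borel colors. Measurable colorings behave better. Conley, Marks, and Tucker-Drob \cite{cmt} proved a measurable version of Brooks's theorem, and Bernshteyn \cite{bern} proved a measurable version of the triangle-free case of Theorem~\ref{thm:joh}, using a general transfer theorem for distributed algorithms.

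A \emph{dicoloring} of a directed graph is a coloring of its vertices with no monochromatic directed cycle. We say that a digraph has \emph{degree at most $d$} if all of its in-degrees and out-degrees are at most $d$. We write $\overleftrightarrow{K}_r$ for the digraph on $r$ vertices with all possible arcs, so $\overleftrightarrow{K}_2$ is a digon. Higgins extended the theorem of Conley, Marks, and Tucker-Drob to this setting.

\begin{thm}\cite{higgins}\label{thm:higgins}
Let $D$ be a Borel digraph of degree at most $d\geq 3$ that does not contain $\overleftrightarrow{K}_{d+1}$. Then $D$ has a $\mu$-measurable $d$-dicoloring for every Borel probability measure $\mu$, and a $\tau$-Baire-measurable $d$-dicoloring for every compatible Polish topology $\tau$.
\end{thm}

Higgins then asked whether measurable dicolorings can be produced by efficient algorithms, and whether Johansson's theorem has a directed analogue \cite[Section~5]{higgins}. The second question goes back to Erd\H{o}s and Neumann-Lara \cite{erdos}. The conjectured bound for digon-free digraphs is $O(d/\log d)$, which would be sharp for random tournaments \cite{em}. The general upper bounds that we have found in the literature are linear in $d$, even for finite digraphs: Harutyunyan and Mohar \cite{hm} obtained $(1-e^{-13})d$ for large $d$, and the constant was lowered by Golowich \cite{gol} and by Kawarabayashi and Picasarri-Arrieta \cite{kpa}.

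Our main result is a sublinear bound that holds in the measurable setting.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all $d,r\geq2$, with $k=\lceil Cd\,(r/\log d)^{c}\rceil$. Let $D$ be a Borel digraph of degree at most $d$ on a standard Borel space $X$, and assume that $D$ does not contain $\overleftrightarrow{K}_r$. Then:
\begin{enumerate}
\item $D$ has a $\mu$-measurable $k$-dicoloring for every Borel probability measure $\mu$ on $X$.
\item $D$ has a $\tau$-Baire-measurable $k$-dicoloring for every compatible Polish topology $\tau$ on $X$.
\item If the underlying graph of $D$ has finite asymptotic separation index, then $D$ has a Borel $k$-dicoloring.
\end{enumerate}
Moreover, for fixed $d$ and $r$, a randomized \LOCAL{} algorithm $k$-dicolors every $n$-vertex digraph satisfying these hypotheses in $(\log\log n)^{O(1)}$ rounds, with probability at least $1-1/n$.
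\end{thm}

In particular, digon-free Borel digraphs are measurably dicolorable with $O(d/(\log d)^c)$ colors. Their Borel dichromatic number can be as large as $d+1$ \cite[Proposition~4.1]{higgins}, so the extra hypothesis in (3) cannot simply be dropped. The theorem answers Higgins's algorithmic question, and it gives a Johansson-type bound with an unbounded saving. It does not reach the conjectured order $d/\log d$: our proof gives $c=1/202$, and we have not tried to optimize this value.

For undirected graphs the method is much more efficient, and it gives the second half of Theorem~\ref{thm:joh} in full.

\begin{thm}\label{thm:clique}
There is an absolute constant $C$ such that, for $d\geq16$ and $r\geq2$, all conclusions of Theorem~\ref{thm:main} hold for proper colorings of $K_r$-free graphs of maximum degree at most $d$, with $k=\lceil Crd\log\log d/\log d\rceil$.
\end{thm}

We build each color class by a random process on vertex weights, an approach due to Johansson. As in the weight adjustment lemma of \cite{oai}, we describe a step of the process by multipliers applied at prescribed rates, and we require their second-order effect to be small at each vertex. There are two new difficulties. First, the clique-free arguments cancel unwanted correlations by concentrating the weights on sparse sets, and a random tournament has no large sparse sets. We instead replace deleted vertices by similar surviving ones, and, where there are too few survivors, we refine a tentative ordering of the vertices. Second, the rates in \cite{oai} come from a separation argument applied to the whole graph, whereas we need rates that can be computed locally. Our rates are explicit, and a small linear correction makes them work at every vertex, however light.

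\section{Preliminaries}

A \emph{digraph} is a pair $D=(X,A)$, where $A\subseteq X^2$ is irreflexive. It is \emph{Borel} if $X$ is a standard Borel space and $A$ is Borel. Neighbors and distances refer to the \emph{underlying graph}, in which the directions of the arcs are forgotten. Proper colorings of a graph are the same as dicolorings of its \emph{symmetrization}, in which every edge is replaced by a digon. All logarithms are natural, $t^+=\max\{t,0\}$, $t^-=(-t)^+$, and $\log^+t=\log\max\{t,1\}$.

Being a dicoloring is not a local condition, so we work with a stronger one. A \emph{ranked $k$-dicoloring} gives each vertex one of $k$ colors and a \emph{rank} from a fixed finite linear order, so that the rank strictly increases along every arc whose ends have the same color. A ranked dicoloring is a dicoloring, and finding one is a locally checkable labeling problem.

In the randomized \LOCAL{} model, each vertex of an $n$-vertex digraph has private random bits, and its output after $t$ rounds is a function of its ball of radius $t$. We may assume that the vertices have distinct identifiers, and we use them to make all arbitrary choices. We need two known results.

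\begin{thm}\cite{fg}, \cite{rg}; see also \cite{ghmn}.\label{thm:lll}
There is an absolute constant $a$ such that the following holds for each fixed $q$. Consider at most $n$ events determined by independent finite-valued random variables. Suppose that each event shares variables with at most $q$ others and has probability at most $(eq)^{-a}$. Then a randomized \LOCAL{} algorithm on the dependency graph finds an assignment avoiding all the events in $(\log\log n)^{O(1)}$ rounds, with probability at least $1-n^{-2}$.
\end{thm}

\begin{thm}\cite{bern}, \cite{bw}\label{thm:transfer}
Let $\cD$ be a class of finite digraphs of bounded degree, closed under taking induced sub-digraphs and adding isolated vertices. Suppose that a locally checkable labeling problem is solved on $\cD$ by a randomized \LOCAL{} algorithm in $o(\log n)$ rounds, with probability at least $1-1/n$. Let $D$ be a Borel digraph whose finite induced sub-digraphs lie in $\cD$. Then the problem has a $\mu$-measurable solution on $D$ for every Borel probability measure $\mu$, and a $\tau$-Baire-measurable solution for every compatible Polish topology $\tau$. If the underlying graph has finite asymptotic separation index, then the problem has a Borel solution.
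\end{thm}

We refer to \cite{bw} for the definition of the asymptotic separation index, which enters only through this theorem. All remaining arguments are finite.

Given positive weights $w$ on a finite set, we write $w(S)=\sum_{u\in S}w(u)$, $\langle f,g\rangle=\sum_u w(u)f(u)g(u)$, and $\|f\|^2=\langle f,f\rangle$. In a weighted graph, a nonempty set $Q$ is \emph{$\theta$-sparse} if the neighbors in $Q$ of each vertex of $Q$ have total weight at most $\theta w(Q)$. The following observation goes back to \cite{aeks}.

\begin{lem}\label{lem:sparse}
Let $0<\theta<1$. In a weighted $K_r$-free graph, every nonempty set $S$ has a $\theta$-sparse subset of weight at least $\theta^rw(S)$.
\end{lem}

\begin{proof}
While the current set is not $\theta$-sparse, replace it by the neighborhood in it of a vertex that witnesses this. The witnesses form a clique, so there are fewer than $r$ replacements.
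\end{proof}

\section{From Local Moves to Dicolorings}

In this section we reduce both theorems to a deterministic statement about weighted digraphs, and we verify that statement for $K_r$-free graphs. Throughout the rest of the paper, $h$ is a real parameter with $h\geq h_0$, where $h_0$ is a sufficiently large absolute constant. It will be the factor that we save over the greedy bound, up to a constant.

Let $D=(X,A)$ be a finite digraph. A \emph{node of depth $j$} is a pair $(x,\sigma)\in X\times\{0,1\}^j$. We say that it lies \emph{over} $x$ and has \emph{slot} $\sigma$. Slots are ordered lexicographically and identified with dyadic subintervals of $[0,1)$. The slot is a tentative position for $x$ in a topological ordering of a color class.

For nodes $u=(x,\sigma)$ and $v=(x',\sigma')$ of the same depth, we say that $v$ \emph{kills} $u$ if
\[
\big((x,x')\in A\text{ and }\sigma\geq\sigma'\big)\quad\text{or}\quad\big((x',x)\in A\text{ and }\sigma<\sigma'\big).
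\]
These are the nodes that become unusable when $x'$ is placed at the start of its slot. Define the symmetric kernel
\[
\kappa(u,v)=\one[v\text{ kills }u]+\one[u\text{ kills }v].
\]

The \emph{children} of $u=(x,\sigma)$ are $ua=(x,\sigma^\frown a)$ for $a\in\{0,1\}$. If $u$ and $v$ have the same slot, $(x,x')\in A$, and $(x',x)\notin A$, then $\kappa(u,v)=1$ and $\kappa(ua,vb)=1+a-b$. The case of a single arc $(x',x)$ is symmetric. In all other cases, either each of $u,v$ kills the other or neither does, and $\kappa(ua,vb)=\kappa(u,v)$. Consequently,
\begin{gather}
\tfrac14\textstyle\sum_{a,b}\kappa(ua,vb)=\kappa(u,v),\qquad \kappa(ua,vb)\leq2\kappa(u,v),\label{eq:avg}\\
\kappa(u1,v1)=\kappa(u,v),\qquad\text{and}\qquad\kappa(u1,v0)=2\text{ whenever $v$ kills $u$}.\label{eq:split}
\end{gather}

A \emph{system} of depth $j$ is a set $V$ of nodes of depth $j$ with weights $w:V\to(0,1]$. Let $K(v)$ be the set of nodes of $V$ killed by $v$, and let $K^{-1}(u)$ be the set of nodes of $V$ that kill $u$. Write $(\kappa f)(u)=\sum_{v}\kappa(u,v)w(v)f(v)$ and $\deg(u)=(\kappa\one)(u)$. The system is \emph{$h$-bounded} if $\deg(u)\leq h$ for all $u\in V$. In that case each $K(v)$ and each $K^{-1}(u)$ has weight at most $h$.

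Let $V'$ be the system of all children of nodes of $V$, with $w(ua)=w(u)/2$. If $V$ is $h$-bounded, then $V'$ is $2h$-bounded by \eqref{eq:avg}. We regard a function on $V$ also as a function on $V'$, giving each child the value of its parent.

\begin{defn}\label{def:plan}
Let $\Gamma\geq h$ and $U\geq3$. A \emph{move} $o$ consists of a \emph{rate} $\lambda_o\in[0,\Gamma]$ and a function $\xi_o:V'\to[-1,U]$. The \emph{drift} of a finite family of moves at $u\in V$ is
\[
\frac12\sum_{a\in\{0,1\}}\sum_o\lambda_o\,\xi_o(ua)\,(\kappa\xi_o)(ua).
\]
The family is an \emph{$(h,\Gamma,U)$-plan} for $V$ if:
\begin{enumerate}
\item for each $v\in V$ it contains a distinguished move, the \emph{pivot move} of $v$, which has rate $w(v)$ and equals $-1$ on all children of nodes of $K(v)$;
\item $\sum_o\lambda_o|\xi_o|\leq\Gamma$ at every node of $V'$; and
\item its drift is at most $h/100$ at every node of $V$.
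\end{enumerate}
Put $T=\lceil10^4\Gamma^2\rceil$. A class of finite digraphs \emph{has local $(h,\Gamma,U)$-plans} if there is a rule that gives a plan for every $h$-bounded system of depth less than $T$ on a member of the class, with the following property. Each move is attached to a vertex, and the moves attached to $x$ are determined by, and supported over, the ball of radius $10$ around $x$.
\end{defn}

By \eqref{eq:avg}, a move whose function comes from $V$ contributes $\lambda_o\xi_o(u)(\kappa\xi_o)(u)$ to the drift at $u$.

Roughly speaking, firing a move multiplies the weights by $1+\xi_o$. We compensate so that each weight keeps its mean, and the drift then measures the growth of the degree of a surviving node. The next lemma controls the errors that arise when several moves fire together.

\begin{lem}\label{lem:mult}
Let $N_o$ be finitely many independent Bernoulli variables with means $p_o$. Let $\xi_o\in[-1,U]$, where $U\geq3$, and suppose that $\sum_op_o|\xi_o|\leq\gamma\leq1/10$. Fix a set $O$ of indices on which $\xi_o=-1$, and put
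\[
M=1+\sum_o(N_o-p_o)\xi_o,\qquad m=M^+\,\one[N_o=0\text{ for all }o\in O].
\]
Define $M'$ and $m'$ in the same way from $\xi'$ and $O'$ satisfying the same assumptions. Then
\[
|\E m-1|\leq2\gamma^2,\qquad \E mm'\leq1+\sum_op_o\xi_o\xi'_o+11\gamma^2,\qquad \E\, m\log^+m\leq5\gamma\log U.
\]
\end{lem}

\begin{proof}
Put $P=\sum_oN_o\xi_o^+$ and $Y=\sum_oN_o\xi_o^-$. Both have mean at most $\gamma$. We have $M^+\leq1+\gamma+P$ and
\[
M^-\leq(Y+\gamma-1)^+\leq\gamma Y+(Y-1)^+\leq\gamma Y+\sum_{o<o'}N_oN_{o'}\xi_o^-\xi_{o'}^-,
\]
where the last step uses $\xi_o^-\leq1$. Hence $\E M^-\leq2\gamma^2$, and the first inequality gives $\E[M^-\mid N_o=1]\leq2\gamma$ for each $o$. Since $\E M=1$, we get $1\leq\E M^+\leq1+2\gamma^2$. If $o\in O$ and $N_o=1$, then $M^+\leq\gamma+P$. Therefore $0\leq\E(M^+-m)\leq2\gamma\sum_{o\in O}p_o\leq2\gamma^2$, which proves the first estimate.

Next,
\[
\E\, M^+M'^-\leq(1+\gamma)\E M'^-+\sum_op_o\xi_o^+\,\E[M'^-\mid N_o=1]\leq5\gamma^2,
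\]
and $\E MM'=1+\sum_op_o(1-p_o)\xi_o\xi_o'\leq1+\sum_op_o\xi_o\xi'_o+\gamma^2$. The second estimate follows from $mm'\leq M^+M'^+\leq MM'+M^+M'^-+M^-M'^+$.

Finally, by Jensen's inequality conditioned on $N_o=1$,
\[
\E(1+\gamma+P)\log(1+\gamma+P)\leq2\gamma(1+\gamma)+\sum_op_o\xi_o^+\log(1+2\gamma+U)\leq5\gamma\log U.\qedhere
\]
\end{proof}

We now use plans to sample one color class. A potential function at each vertex shows that a constant fraction of its expected weight survives to the end of the process.

\begin{prop}\label{prop:sample}
Let $D$ belong to a class with local $(h,\Gamma,U)$-plans. Suppose that its underlying graph has maximum degree at most $\Delta$, where $1000\,\Gamma\log U\leq\log\Delta$. Then in $O(T)$ rounds one can sample a set $I\subseteq X$, with ranks from a finite linear order depending only on $T$, such that:
\begin{enumerate}
\item the rank strictly increases along every arc inside $I$;
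\item $\Prob(x\in I)\geq h/(40\Delta)$ for every vertex $x$; and
\item $\E|I\cap S|^2\leq\Delta^{1/3}$ for every $S\subseteq X$ with $|S|\leq\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $h_0\leq h\leq\log\Delta$, so $\Delta$ is large. Put $w_0=h/(4\Delta)$, $L=\frac18\log\Delta$, and $\gamma=\Gamma/T$. Start with all nodes of depth $0$, each with weight $w_0$ and \emph{load} $\ell=0$. Their degrees are at most $h/2$. For $j=0,\dots,T-1$, given an $h$-bounded system $V$ of depth $j$, do the following.
\begin{itemize}
\item Take the plan for $V$, and fire each move $o$ independently with probability $p_o=\lambda_o/T$. A node is \emph{active} if its pivot move fires. It is \emph{selected} if it is active and neither kills nor is killed by an active node.
\item For $ua\in V'$, define $m(ua)$ as in Lemma~\ref{lem:mult}, using the values $\xi_o(ua)$ and the set $O$ of pivot moves of nodes of $K^{-1}(u)$. Give $ua$ the weight $w(u)m(ua)/2$ and the load $\ell(u)+\log^+m(ua)$.
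\item Using these new values, simultaneously discard all nodes with weight zero or with $\deg/h+\ell/L>1$.
\end{itemize}
The remaining nodes have degree at most $h$ and load at most $L$. A node of depth $j$ has weight at most $2^{-j}w_0e^{\ell}$. Thus the total weight $W_j(x)$ of the nodes of depth $j$ over $x$ always satisfies
\begin{equation}\label{eq:cap}
W_j(x)\leq w_0\Delta^{1/8}\leq1,
\end{equation}
and the process is well defined. Each step takes a bounded number of rounds.

Let $I$ be the set of vertices over which some node is selected. For each $x\in I$, choose one such node. The rank of $x$ is the pair consisting of the left endpoint of its slot and its depth, with pairs ordered lexicographically. Suppose that $(x,x')$ is an arc inside $I$, with chosen nodes $u$ over $x$ and $v$ over $x'$. If $u$ has smaller depth than $v$, then the ancestor of $v$ at that depth is not killed by $u$, so its slot is at least the slot of $u$. Otherwise, the ancestor of $u$ at the depth of $v$, possibly $u$ itself, is not killed by $v$, so its slot is strictly smaller than the slot of $v$. In both cases $x$ has smaller rank than $x'$. This proves (1).

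Fix $x$, and consider the following sum over the nodes of depth $j$ over $x$:
\[
\Psi_j=\sum_uw(u)\left(1-\frac{\deg(u)}h-\frac{\ell(u)}L\right).
\]
Then $\Psi_0\geq w_0/2$ and $\Psi_j\leq W_j(x)$. Discarding can only increase this sum, since it removes nonpositive terms and lowers degrees. Condition on the first $j$ steps. By Lemma~\ref{lem:mult}, \eqref{eq:avg}, and the bound on the drift,
\[
\frac12\sum_a\sum_{v,b}\kappa(ua,vb)\frac{w(v)}2\,\E[m(ua)m(vb)]\leq\deg(u)+\frac h{100T}+11\gamma^2h.
\]
Combining this with the other two estimates of Lemma~\ref{lem:mult} and removing the conditioning gives
\[
\E\Psi_{j+1}\geq\E\Psi_j-\left(13\gamma^2+\frac1{100T}+\frac{5\gamma\log U}L\right)\E W_j(x)\geq\E\Psi_j-\frac{\E W_j(x)}{10T}.
\]
Also $\E W_j(x)\leq(1+2\gamma^2)^Tw_0\leq2w_0$. It follows that $\E W_j(x)\geq\E\Psi_j\geq w_0/4$ for all $j\leq T$. A node $u$ is selected with conditional probability at least $(w(u)/T)(1-h/T)\geq w(u)/(2T)$. So the expected number of selected nodes over $x$ is at least $w_0/8$.

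Let $N_S$ count the active nodes over a set $S$ during the whole process. By \eqref{eq:cap} and the conditional independence of the firings, $\E N_S(N_S-1)\leq(|S|w_0\Delta^{1/8})^2$ and $\E N_S\leq|S|w_0\Delta^{1/8}$. This gives (3), since $|I\cap S|\leq N_S$ and $h\leq\log\Delta$. Taking $S=\{x\}$ gives $\Prob(x\in I)\geq w_0/8-w_0^2\Delta^{1/4}\geq w_0/10$, which is (2).
\end{proof}

Because this sampler is local and treats every vertex well, the local lemma turns independent samples into a dicoloring.

\begin{thm}\label{thm:reduce}
Let $\cD$ be a class of finite digraphs, closed under taking induced sub-digraphs, that has local $(h,\Gamma,U)$-plans. Fix $d$ with $2000\,\Gamma\log U\leq\log d$. Then a randomized \LOCAL{} algorithm finds a ranked $O(d/h)$-dicoloring of every $n$-vertex member of $\cD$ of degree at most $d$ in $(\log\log n)^{O(1)}$ rounds, with probability at least $1-1/n$. The constant in $O(d/h)$ is absolute.
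\end{thm}

\begin{proof}
Suppose that the underlying graph on the uncolored vertices has maximum degree at most $\Delta$, where $\Delta\geq\sqrt d$. Apply Proposition~\ref{prop:sample} to the digraph that they induce, and take independent samples $I_1,\dots,I_k$, where $k=\lceil150\Delta/h\rceil$. Give each covered vertex the index of the first sample containing it, together with its rank in that sample.

Fix a vertex $x$, and let $S_i$ be the set of its neighbors outside $I_1\cup\dots\cup I_i$. Put $\theta=\Delta^{-1/2}$. If $|S_i|>\Delta/2$, then
\[
\E\big[e^{-\theta|I_{i+1}\cap S_i|}\mid I_1,\dots,I_i\big]\leq1-\frac{\theta h}{80}+\theta^2\Delta^{1/3}\leq e^{-\theta h/100}.
\]
By induction, $\E\big[e^{\theta|S_i|}\one[|S_i|>\Delta/2]\big]\leq e^{\theta\Delta-i\theta h/100}$. Hence the event $|S_k|>\Delta/2$ has probability at most $e^{-\sqrt\Delta}$.

Regard all random choices made at one vertex as a single variable. It may be taken to be finite-valued, since only finitely many firing probabilities can occur there. The event above depends on the variables within distance $O(T)=O(\log^2\Delta)$ of $x$, so it shares variables with at most $e^{O(\log^3\Delta)}$ other such events. Theorem~\ref{thm:lll} therefore lets us avoid all of them, which halves the bound on the degree of the uncolored part.

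Start with $\Delta=2d$, and repeat this with fresh colors until $\Delta<\sqrt d$. Then properly color the remaining underlying graph with at most $\sqrt d+1$ new colors, which takes $O(\log^*n)$ rounds for fixed $d$ \cite{linial}. In total we use at most $600d/h+O(\log d)+\sqrt d+1=O(d/h)$ colors. The number of stages does not depend on $n$, so the failure probability is at most $1/n$ for large $n$. Digraphs of bounded order can be handled by exhaustive search.
\end{proof}

For $K_r$-free graphs, Johansson's idea of concentrating a neighborhood on a sparse subset already gives a plan.

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
We show that symmetrizations of $K_r$-free graphs have local $(h,3h,h^{4r})$-plans. Here $\kappa$ is twice the adjacency matrix of a $K_r$-free graph on the nodes, and $K(v)$ is the neighborhood of $v$ in that graph.

Put $\theta=h^{-2}$. For each $v$, use Lemma~\ref{lem:sparse} repeatedly to split $K(v)$ into $\theta$-sparse pieces of weight at least $\theta^{r+1}$ and one further piece $R$, possibly empty, of weight less than $\theta$. Set $q_Q=w(Q)/(2h)$ for each sparse piece $Q$, and choose $q_R\geq1/2$ so that these numbers sum to $1$. The pivot move of $v$ is $-\one_{K(v)}$. For each piece $Q$, including $R$, add the move $q_Q^{-1}\one_Q-\one_{K(v)}$ with rate $w(v)q_Q$. All values are at most $2h\theta^{-r-1}\leq h^{4r}$, and $\sum_o\lambda_o|\xi_o|\leq3h$.

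Let $u,y\in K(v)$. The sum of $\lambda_o\xi_o(u)\xi_o(y)$ over the moves just defined for $v$ equals $w(v)/q_Q$ if $u$ and $y$ lie in the same piece $Q$, and it equals $0$ otherwise. So these moves contribute at most $4\theta h\,w(v)$ to the drift at $u$. The total drift is at most $4\theta h^2=4$, and we have a plan.

Take $h=\log d/(24000\,r\log\log d)$. If $h\geq h_0$, apply Theorems~\ref{thm:reduce} and~\ref{thm:transfer}. If $h<h_0$, then $k\geq d+1$ for a suitable $C$, and we use the algorithm of \cite{linial} in place of Theorem~\ref{thm:reduce}.
\end{proof}

\section{A Measurable Johansson-Type Theorem for Dicolorings}

In this section we prove Theorem~\ref{thm:main}. What remains is the following statement.

\begin{prop}\label{prop:plan}
The finite digraphs that do not contain $\overleftrightarrow K_r$ have local $(h,\Gamma,U)$-plans with $\Gamma=h^{56}$ and $\log U=2rh^{145}$.
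\end{prop}

Here is the idea. We partition each set $K(z)$ into classes of nodes that behave alike. When a pivot kills part of a class, we transfer the lost weight to the rest of that class, and this barely changes any degree. The transfer is impossible when the pivot kills almost all of the class. In that case, \eqref{eq:split} shows that, after one more digit is revealed, the conflicts between the class and its killers are much stronger than the conflicts inside the class. This gives an additional move with negative drift on its support. Subtracting a small multiple of its image under $\kappa$ extends the gain to every node that sees the class.

Fix an $h$-bounded system $V$ of depth $j<T\leq h^{113}$ on a digraph with no $\overleftrightarrow K_r$. Set
\[
\delta=h^{-3},\quad\varepsilon=h^{-10},\quad\rho=h^{-66},\quad\eta=h^{-29},\quad\Lambda=h^{53},\quad J=rh^{145}.
\]

We first decide which sets $K(z)$ are used to compensate for a given pivot. Let
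\[
Z(v)=\{z\in V:w(K(v)\cap K(z))\geq\delta\}.
\]
Then $z\in Z(v)$ if and only if $v\in Z(z)$. Since $\sum_zw(z)w(K(v)\cap K(z))\leq h^2$, we have $w(Z(v))\leq h^5$. Put
\[
n(v,y)=w(Z(v)\cap K^{-1}(y)),\qquad R(v)=\{y\in K(v):n(v,y)<\delta\}.
\]
Let $f_v(y)=1/n(v,y)$ for $y\in K(v)\setminus R(v)$, and let $f_v=0$ elsewhere. Then $0\leq f_v\leq1/\delta$ and
\begin{equation}\label{eq:share}
\one_{K(v)}=\one_{R(v)}+\sum_{z\in Z(v)}w(z)f_v\one_{K(z)}.
\end{equation}

Write $F_Q=\langle F,\one_Q\rangle/w(Q)$ for the mean of a function $F$ on a nonempty set $Q$. Call $Q$ \emph{good} if $w(Q)\geq e^{-J}$, all nodes of $Q$ have the same slot, and $Q$ is $\frac1{10}$-sparse in the graph that joins two nodes when their vertices form a digon. The next lemma is proved by an energy increment, as in the weak regularity lemma of Frieze and Kannan \cite{fk}.

\begin{lem}\label{lem:reg}
Each $K(z)$ has a partition $\cP_z$ with the following properties.
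\begin{enumerate}
\item The classes that are not good have total weight at most $\varepsilon$.
\item For every $\varphi:V\to[0,2]$ we have $\sum_{v\in Z(z)}w(v)e_\varphi(v,z)\leq\rho$, where
\[
e_\varphi(v,z)=\sum_{Q\in\cP_z}\Big(\delta\,\big|\langle f_v-(f_v)_Q,\varphi\one_Q\rangle\big|+\big|\langle\one_{K(v)}-(\one_{K(v)})_Q,\varphi\one_Q\rangle\big|\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The digon graph is $K_r$-free. By repeated use of Lemma~\ref{lem:sparse}, any set can be split into at most $n_0=\lceil12\cdot10^r\log h\rceil$ sets that are $\frac1{10}$-sparse and a remainder with at most an $h^{-12}$ fraction of its weight. To \emph{clean} a partition is to do this to every class.

Start with the partition of $K(z)$ into slots, and clean it. For $v\in Z(z)$, let $F_{v,1}$ and $F_{v,2}$ be the restrictions of $\delta f_v$ and $\one_{K(v)}$ to $K(z)$. They take values in $[0,1]$. Let $E_\cP$ denote averaging over the classes of $\cP$, and define the \emph{energy} of $\cP$ to be $\sum_{v,i}w(v)\|E_\cP F_{v,i}\|^2$. It lies in $[0,2h^6]$ and does not decrease under refinement.

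Suppose that (2) fails for the current partition $\cP$. By convexity, it fails for some $\varphi=2\cdot\one_S$. Let $\cP'$ be the refinement of $\cP$ by $S$. For each $Q\in\cP$, the function $\varphi\one_Q$ is constant on the classes of $\cP'$. So the Cauchy--Schwarz inequality gives
\[
\rho<2\sqrt h\sum_{v,i}w(v)\|E_{\cP'}F_{v,i}-E_\cP F_{v,i}\|\leq\Big(8h^6\sum_{v,i}w(v)\|E_{\cP'}F_{v,i}-E_\cP F_{v,i}\|^2\Big)^{1/2}.
\]
Thus the energy of $\cP'$ exceeds that of $\cP$ by at least $\rho^2/(8h^6)$. Clean $\cP'$ and continue.

After at most $16h^{144}$ repetitions, (2) holds. The number of classes is then at most
\[
2^j(2n_0+2)^{16h^{144}+1}\leq e^{J/2}.
\]
So the classes of weight less than $e^{-J}$ have total weight at most $e^{-J/2}$. The remainders in the last cleaning have total weight at most $h^{-11}$. This gives (1).
\end{proof}

The partition $\cP_z$ can be chosen from the data within distance $3$ of the vertex under $z$. For $Q\in\cP_z$, let
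\[
Y_Q=\{v\in V:w(Q\cap K(v))\geq(1-\varepsilon)w(Q)\},\qquad s_Q=w(Y_Q).
\]
Thus $Y_Q$ consists of the nodes that kill almost all of $Q$. Since $\sum_vw(v)w(Q\cap K(v))\leq hw(Q)$, we have $s_Q\leq2h$. Call $Q$ \emph{dominated} if it is good and $s_Q>0$. For such a class, put
\[
Q^*=\{y\in Q:w(Y_Q\setminus K^{-1}(y))\leq s_Q/10\}.
\]
Since $\sum_{y\in Q}w(y)w(Y_Q\setminus K^{-1}(y))\leq\varepsilon s_Qw(Q)$, Markov's inequality gives
\begin{equation}\label{eq:core}
w(Q\setminus Q^*)\leq10\varepsilon w(Q).
\end{equation}
For $u\in V$, define
\[
\theta_Q(u)=\frac{(\kappa\one_{Q^*})(u)}{w(Q)},\qquad\Phi(u)=\sum_z\ \sum_{\substack{Q\in\cP_z\\\text{dominated}}}w(z)w(Q)\big(s_Q\theta_Q(u)\big)^2.
\]
We will show that the drift of the pivot moves is controlled by $\Phi$, and then cancel it with further moves.

Write $p_{v,Q}=w(Q\cap K(v))/w(Q)$. The pivot move of $v$ has rate $w(v)$ and function
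\[
\xi_v=-\one_{K(v)}+\sum_{z\in Z(v)}w(z)\sum_{\substack{Q\in\cP_z\\v\notin Y_Q}}\frac{(f_v)_Q}{1-p_{v,Q}}\,\one_{Q\setminus K(v)}.
\]
This function equals $-1$ on $K(v)$ and is nonnegative elsewhere. Each fraction in the sum is at most $1/(\delta\varepsilon)=h^{13}$, and only the nodes $z\in K^{-1}(u)$ contribute to $\xi_v(u)$. Hence
\begin{equation}\label{eq:pivot}
|\xi_v(u)|\leq h^{14},\qquad\sum_vw(v)|\xi_v(u)|\leq h+h\cdot h^5\cdot h^{13}\leq2h^{19}.
\end{equation}

\begin{lem}\label{lem:pivot}
The drift of the pivot moves at any $u\in V$ is at most $28+h^{23}\Phi(u)$.
\end{lem}

\begin{proof}
Let $\varphi=\kappa(u,\cdot)$. Then $0\leq\varphi\leq2$ and $\langle\varphi,\one\rangle\leq h$, and the drift is $\sum_vw(v)\xi_v(u)\langle\xi_v,\varphi\rangle$. On a class $Q$ with $v\notin Y_Q$ we have
\[
\frac{(f_v)_Q}{1-p_{v,Q}}(1-\one_{K(v)})-f_v=\big((f_v)_Q-f_v\big)+\frac{(f_v)_Q}{1-p_{v,Q}}\big(p_{v,Q}-\one_{K(v)}\big).
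\]
Together with \eqref{eq:share}, this gives $\langle\xi_v,\varphi\rangle=\mathrm{err}_v-\langle\one_{R(v)},\varphi\rangle-\mathrm{dom}_v$, where
\[
|\mathrm{err}_v|\leq h^{13}\sum_{z\in Z(v)}w(z)e_\varphi(v,z),\qquad\mathrm{dom}_v=\sum_{z\in Z(v)}w(z)\sum_{\substack{Q\in\cP_z\\v\in Y_Q}}\langle f_v\one_Q,\varphi\rangle\geq0.
\]
Since $\xi_v(u)\geq0$ unless $v$ kills $u$, the drift is at most
\begin{equation}\label{eq:three}
\sum_vw(v)|\xi_v(u)||\mathrm{err}_v|+\sum_{v\in K^{-1}(u)}w(v)\langle\one_{R(v)},\varphi\rangle+\sum_{v\in K^{-1}(u)}w(v)\,\mathrm{dom}_v.
\end{equation}

\begin{claim}
The first sum in \eqref{eq:three} is at most $2$.
\end{claim}

\begin{proof}[Proof of Claim]
Put $\alpha(z)=\sum_{v\in Z(z)}w(v)|\xi_v(u)|$ and $\beta(z)=\langle\one_{K(z)},\varphi\rangle$. Then $\sum_zw(z)\alpha(z)\leq2h^{24}$ by \eqref{eq:pivot}, and $\sum_zw(z)\beta(z)\leq h^2$. Also $e_\varphi(v,z)\leq2\beta(z)$. By Lemma~\ref{lem:reg} and \eqref{eq:pivot},
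\[
\sum_{v\in Z(z)}w(v)|\xi_v(u)|e_\varphi(v,z)\leq\min\{h^{14}\rho,\,2\alpha(z)\beta(z)\}\leq\sqrt{2h^{14}\rho\,\alpha(z)\beta(z)}.
\]
Multiply by $h^{13}w(z)$ and sum over $z$. By Cauchy--Schwarz, the result is at most $h^{13}\sqrt{2h^{14}\rho\cdot2h^{24}\cdot h^2}=2$.
\end{proof}

\begin{claim}
The second sum in \eqref{eq:three} is at most $2$.
\end{claim}

\begin{proof}[Proof of Claim]
The sum is $\langle F,\varphi\rangle$, where $F=\sum_{v\in K^{-1}(u)}w(v)\one_{R(v)}$. We have
\[
\|F\|^2=\sum_{v,z\in K^{-1}(u)}w(v)w(z)\,w(R(v)\cap R(z)).
\]
The pairs with $z\notin Z(v)$ contribute at most $\delta h^2$. So do the other pairs, since for each $v$,
\[
\sum_{z\in Z(v)}w(z)\,w(R(v)\cap K(z))=\sum_{y\in R(v)}w(y)n(v,y)\leq\delta h.
\]
As $\|\varphi\|^2\leq2h$, we get $\langle F,\varphi\rangle\leq\sqrt{2\delta h^2\cdot2h}=2$.
\end{proof}

\begin{claim}
The third sum in \eqref{eq:three} is at most $24+h^{23}\Phi(u)$.
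\end{claim}

\begin{proof}[Proof of Claim]
In each $K(z)$, the classes that are not good and the sets $Q\setminus Q^*$ for dominated $Q$ together have weight at most $\varepsilon+10\varepsilon h\leq11\varepsilon h$. Their contribution is at most $h\cdot h^5\cdot(2/\delta)\cdot11\varepsilon h=22$. The rest of the sum is at most
\[
\frac1\delta\sum_{z,Q}w(z)w(Q)\,\nu_{z,Q}\,\theta_Q(u),\qquad\text{where}\quad\nu_{z,Q}=w\big(K^{-1}(u)\cap Z(z)\cap Y_Q\big)\leq s_Q
\]
and $Q$ ranges over the dominated classes of $\cP_z$. Considering separately the cases $\theta_Q(u)\leq\varepsilon$, $s_Q\leq\varepsilon$, and $\theta_Q(u),s_Q>\varepsilon$, we see that
\[
\nu_{z,Q}\,\theta_Q(u)\leq\varepsilon\nu_{z,Q}+\varepsilon\theta_Q(u)+\varepsilon^{-2}\big(s_Q\theta_Q(u)\big)^2.
\]
Moreover, $\sum_{z,Q}w(z)w(Q)\nu_{z,Q}\leq h\cdot h^5\cdot h$ and $\sum_{z,Q}w(z)w(Q)\theta_Q(u)\leq\sum_zw(z)\beta(z)\leq h^2$. So the rest of the sum is at most
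\[
\delta^{-1}\big(\varepsilon h^7+\varepsilon h^2+\varepsilon^{-2}\Phi(u)\big)\leq2+h^{23}\Phi(u).\qedhere
\]
\end{proof}

The three claims prove the lemma.
\end{proof}

We turn to the remaining moves. This is the only place where the two children of a node are treated differently. For each $z\in V$, each dominated $Q\in\cP_z$, and each $t\in\{1.2,1.3\}$, define $\zeta=\zeta_{Q,t}$ on $V'$ by
\[
\zeta(v0)=-1\quad(v\in Y_Q),\qquad\zeta(y1)=\frac{t\,s_Q}{w(Q^*)}\quad(y\in Q^*),
\]
and $\zeta=0$ elsewhere. The corresponding \emph{ordering move} has rate $\Lambda w(z)w(Q)$ and function
\[
\xi=\tfrac12(\zeta-\eta\,\kappa\zeta).
\]
We use two values of $t$ so that, at a node which sees $Q^*$, the positive and negative parts of $\kappa\zeta$ cannot cancel in both moves.

\begin{lem}\label{lem:order}
The ordering moves take values in $[-1,e^{2J}]$ and satisfy $\sum_o\lambda_o|\xi_o|\leq4h^{55}$ at every node of $V'$. Their drift at any $u\in V$ is at most $36-h^{23}\Phi(u)$.
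\end{lem}

\begin{proof}
Fix $z$, $Q$, and $t$, and write $s=s_Q$ and $g=\kappa\zeta$. In $V'$, the negative and positive parts of $\zeta$ have weighted sums $s/2$ and $ts/2$. Hence
\begin{equation}\label{eq:g}
|g|\leq3s\leq6h,\qquad|\kappa g|\leq6hs\leq12h^2.
\end{equation}
Since $-1\leq\zeta\leq3he^J$, the function $\xi$ takes values in $[-1,e^{2J}]$.

We first show that $g$ and $\zeta$ have opposite signs on the support of $\zeta$. By \eqref{eq:core}, a node $v\in Y_Q$ kills at least a $1-2\varepsilon$ fraction of the weight of $Q^*$. So \eqref{eq:split} gives
\[
g(v0)\geq(1-2\varepsilon)ts-s\geq s/10.
\]
Now let $y\in Q^*$. Within one slot, $\kappa$ equals $2$ only on digons. Since $Q$ is good, $(\kappa\one_{Q^*})(y)\leq w(Q^*)+w(Q)/10\leq1.2\,w(Q^*)$. By \eqref{eq:split} and the definition of $Q^*$,
\[
g(y1)\leq0.6\,ts-0.9\,s\leq-s/10.
\]
Thus $\zeta g\leq-s|\zeta|/10$ everywhere. By \eqref{eq:g}, we also have $\eta|\kappa g|\leq s/10$. Therefore, at every node of $V'$,
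\begin{equation}\label{eq:feedback}
4\,\xi\cdot\kappa\xi=\zeta g-\eta\,\zeta\cdot\kappa g-\eta g^2+\eta^2g\cdot\kappa g\leq-\eta g^2+12\eta^2h^2|g|.
\end{equation}

Next we sum over all ordering moves $o$, writing $\zeta_o$ and $g_o$ for the corresponding functions. A node $y$ lies in one class of $\cP_z$ for each $z\in K^{-1}(y)$, so $\sum_o\lambda_o|\zeta_o(y1)|\leq6\Lambda h^2$. For a node $v$ we have
\[
\sum_o\lambda_o|\zeta_o(v0)|\leq2\Lambda\sum_zw(z)\sum_{\substack{Q\in\cP_z\\v\in Y_Q}}w(Q)\leq4\Lambda\sum_zw(z)\,w(K(z)\cap K(v))\leq4\Lambda h^2.
\]
Since $V'$ is $2h$-bounded, it follows that $\sum_o\lambda_o|g_o|\leq12\Lambda h^3$ everywhere. This gives $\sum_o\lambda_o|\xi_o|\leq3\Lambda h^2+6\eta\Lambda h^3\leq4h^{55}$. It also shows that the last term of \eqref{eq:feedback} contributes at most $36\Lambda\eta^2h^5=36$ to the drift.

It remains to estimate the term $-\eta g^2$. Fix $u\in V$ and a dominated class $Q$, and let $g_t=\kappa\zeta_{Q,t}$. By the first identity in \eqref{eq:split},
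\[
g_{1.3}(u1)-g_{1.2}(u1)=\frac{s_Q}{10\,w(Q^*)}\sum_{y\in Q^*}\frac{w(y)}2\kappa(u,y)\geq\frac{s_Q\theta_Q(u)}{20}.
\]
Hence $g_{1.2}(u1)^2+g_{1.3}(u1)^2\geq(s_Q\theta_Q(u))^2/800$. Summing with the rates $\Lambda w(z)w(Q)$, we find that the term $-\eta g^2$ contributes at most
\[
-\frac{\Lambda\eta}{8\cdot800}\,\Phi(u)=-\frac{h^{24}}{6400}\,\Phi(u)\leq-h^{23}\Phi(u)
\]
to the drift at $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plan}]
Take all pivot moves and all ordering moves. Their rates are at most $\Lambda h\leq\Gamma$. By \eqref{eq:pivot} and Lemma~\ref{lem:order}, their values lie in $[-1,U]$, and $\sum_o\lambda_o|\xi_o|\leq2h^{19}+4h^{55}\leq\Gamma$. By Lemmas~\ref{lem:pivot} and~\ref{lem:order}, the drift is at most $64\leq h/100$ at every node. Attach the pivot move of $v$ to the vertex under $v$, and the ordering moves of $z$ to the vertex under $z$. Each move is then determined by, and supported over, the ball of radius $5$ around its vertex.
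\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c=1/202$ and $h=(\log d/r)^c$. If $h\geq h_0$, then the parameters of Proposition~\ref{prop:plan} satisfy
\[
2000\,\Gamma\log U=4000\,rh^{201}\leq rh^{202}=\log d.
\]
So Theorem~\ref{thm:reduce} gives an algorithm for ranked $k$-dicoloring, provided that $C$ is large enough. If $h<h_0$, then $k\geq2d+1$ provided that $C\geq3h_0$, and the algorithm of \cite{linial} properly colors the underlying graph. In either case, Theorem~\ref{thm:transfer}, applied to the problem of finding a ranked $k$-dicoloring, gives (1), (2), and (3).
\end{proof}

\section{Future Directions}

\textbf{The optimal number of colors.} Theorem~\ref{thm:reduce} would give $O(d/\log d)$ colors from local plans with $\Gamma\log U=O(h)$. The largest loss in our construction comes from the ordering moves, which concentrate weight on a single class of a very fine partition. We do not know how to avoid a loss that is polynomial in $h$.

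\begin{quest}
Is every digon-free Borel digraph of degree at most $d$ measurably dicolorable with $O(d/\log d)$ colors?
\end{quest}

For undirected graphs, the weight adjustments of \cite{oai} have the right entropy cost, but we do not know whether their rates can be chosen locally.

\begin{quest}
Can the factor $\log\log d$ be removed from Theorem~\ref{thm:clique}?
\end{quest}

\textbf{Hypergraph colorings.} Higgins also records a question arising from work of Day and Marks \cite[Section~5]{higgins}. Consider the free part of the shift action of the group $\langle\alpha,\beta,\gamma\mid\alpha^2=\beta^2=\gamma^2=1\rangle$. Is there a Borel set such that both it and its complement meet every orbit of each of $\langle\alpha,\beta\rangle$, $\langle\beta,\gamma\rangle$, and $\langle\gamma,\alpha\rangle$? These orbits are infinite paths in a Schreier graph of degree $3$, so the following observation gives a positive answer.

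\begin{prop}
Every Borel graph of maximum degree at most $3$ has a Borel $2$-coloring in which each monochromatic path has at most $7$ vertices.
\end{prop}

\begin{proof}
By \cite{kst}, there is a partition into four Borel independent sets. Treat them in order, giving each vertex the least of the two colors that appears on at most one of its previously colored neighbors. No interior vertex of a monochromatic path is colored later than both of its neighbors on the path. So, along the path, the index of the independent set first strictly decreases and then strictly increases.
\end{proof}

It would be interesting to know which other finite families of infinite subgroups admit such a Borel set.

\end{document}
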